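\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\renewcommand{\phi}{\varphi}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak r}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\coker}{coker}
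\DeclareMathOperator{\divi}{div}

\title[Conductors and discriminants of covers]{Conductors and discriminants of covers of the projective line in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve of positive genus over the fraction field $K$ of a discrete valuation ring with perfect residue field, and let $\cX$ be its minimal proper regular model. Suppose that $\cha K\ne2$. Let $C\to\P^1_K$ be a simply branched cover of any degree, with discriminant form $D$ of degree $b$. We prove that $-\Art(\cX/S)\le\nu(2^{-2b}\disc D)$, whatever the residue characteristic. In degree $2$ this is the conductor-discriminant inequality for hyperelliptic curves, and every curve admits a simply branched cover. For covers with arbitrary ramification indices and monodromy, we prove the inequality known for tame cyclic covers up to a factor of $9$, again in every residue characteristic.
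\end{abstract}

\maketitle

\section{Introduction}
\subsection{}
Fix a discrete valuation ring $R$ with fraction field $K$, valuation $\nu$, uniformizer $t$ and perfect residue field $k$, and put $S=\Spec R$. Let $C/K$ be a smooth, projective, geometrically integral curve of genus $g\ge1$. The Artin conductor of a proper regular model $X$ of $C$ is defined by
\[ -\Art(X/S)=\chi(X_{\overline k})-\chi(X_{\overline K})+\Sw H^1_{\mathrm{et}}(C_{\overline K},\Q_\ell)\qquad(\ell\ne\cha k). \]
If $N$ is the number of components of $X_{\overline k}$ and $\tilde f$ is the conductor exponent of the Jacobian, then
\begin{equation}\label{liu}
-\Art(X/S)=N-1+\tilde f
\end{equation}
by \cite[Proposition 1]{Liu94}. This number is therefore smallest for the minimal proper regular model $\cX$. One would like to bound it by a discriminant, which can be computed without resolving singularities.

For elliptic curves, $-\Art(\cX/S)$ is the valuation of the minimal discriminant, by the formula of Ogg and Saito \cite{Sai88}. In genus $2$ the equality becomes an inequality \cite{Liu94}. Srinivasan \cite{Sri15} proved the inequality for hyperelliptic curves of any genus with rational Weierstrass points, when $\cha k\ne2$. The rationality hypothesis was weakened in \cite{Sri19} and removed by Obus and Srinivasan \cite{OS}. More recently, Obus, Srinivasan and Stewart \cite{OSS26,Ste26} treated the cyclic covers $y^n=f(x)$ with $\cha k\nmid n$. In the hyperelliptic and cyclic cases the method is to resolve the branch locus on $\P^1_R$ and count components. It relies on tameness.

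Our results concern covers that need be neither Galois nor tame along the special fiber. Let $\phi\colon C\to\P^1_K$ be a finite separable morphism of degree $n$, and let $W$ be the normalization of $\P^1_R$ in $K(C)$. Then $W\to\P^1_R$ is finite and flat. Its discriminant is a binary form $D$ over $R$ of degree
\[ b=2g-2+2n, \]
well defined up to a unit. Call $\phi$ \emph{simple} if $D$ has distinct zeros over $\overline K$. If $\cha K\neq2$, this says that every geometric fiber has at least $n-1$ points, and we put
\[ \Delta_\phi=2^{-2b}\disc(D). \]

\begin{thm}\label{main}
Assume that $\cha K\ne2$. Let $\phi\colon C\to\P^1_K$ be a simple cover of any degree $n$. Then
\[ -\Art(\cX/S)\le\nu(\Delta_\phi). \]
If equality holds, then the singularities of $W$ are rational double points and $\cX$ is the minimal resolution of $W$. For $n=2$ the converse is also true.
\end{thm}

There is no hypothesis on $\cha k$ or on the field of definition of the branch points. When $n=2$, a Weierstrass equation $y^2+Qy=P$ over $R$ defines an order in $\O_W$, so $D$ divides $4P+Q^2$. As $2b=4(g+1)$, the theorem bounds the conductor by the usual minimal discriminant, and so contains the main results of \cite{Sri15,Sri19,OS}. It applies to every curve, since a general pencil in a sufficiently ample linear system defines a simple cover over $K$. Equality occurs in every degree (Remark~\ref{sharp}).

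Up to a unit, $\Delta_\phi$ is the discriminant of the hyperelliptic equation $y^2=D$. Over $p$-adic fields with $p>n$, Spencer \cite{Spe24} showed that this hyperelliptic curve and $C$ have the same wild conductor exponent. Theorem~\ref{main} also controls the tame part and the number of components, and it includes the primes $p\le n$.

Now allow arbitrary ramification. Call $\phi$ \emph{admissible} if its geometric ramification indices are invertible in $K$ and the points above its branch points are separable over $K$. Every cover is admissible when $\cha K=0$, and so is every simple cover when $\cha K\ne2$. Let $\alpha_1,\dots,\alpha_r\in\P^1(\overline K)$ be the branch points, and let $B$ be a primitive binary form over $R$ with these simple zeros. Write $\alpha_i=[u_i:v_i]$ with $\min(\nu(u_i),\nu(v_i))=0$, and set
\[ d_i=n-\#\phi^{-1}(\alpha_i),\qquad \theta_i=\sum_{j\ne i}\nu(u_iv_j-u_jv_i). \]
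Thus $\sum d_i=b$ and $\sum\theta_i=\nu(\disc B)$. Finally, let $s\ge0$ be the least integer such that $t^s$ lies in the different of $W/\P^1_R$ at each generic point of the special fiber.

\begin{thm}\label{general}
Let $\phi\colon C\to\P^1_K$ be an admissible cover of degree $n$. Then
\[ -\Art(\cX/S)\ \le\ 6\sum_{i=1}^r d_i\theta_i+11\,b\,s\ \le\ 9(n-1)\,\nu\bigl(\disc(t^sB)\bigr). \]
\end{thm}

For $y^n=f(x)$ with $\cha k\nmid n$, the form $t^sB$ is the radical of the homogenization of $f$, and the bound of \cite{OSS26} is $(n-1)\nu(\disc(t^sB))$. Theorem~\ref{general} drops both cyclicity and the condition on $\cha k$, but loses a constant factor. We do not know whether the factor $9$ can be replaced by $1$ for all covers; see Remark~\ref{open}.

We do not construct a regular model explicitly. We take the minimal resolution of $W$ and contract its exceptional $(-2)$-curves (Section~\ref{models}). Bloch's formula expresses the conductor through the sheaf $\cM$ of differentials of this model relative to $\P^1_R$ (Section~\ref{euler}). The main estimate is that $\cM$ becomes semipositive on the special fiber after twisting by four times the ramification divisor (Section~\ref{lower}). For a simple cover, half of the Hessian gives a canonical twisted section of $\cM$ (Section~\ref{hessian}). The classical model for this step is the formula for the Euler characteristic of a multiple plane in terms of its ramification curve and cusps \cite{Ive70}. Here the cusp locus may contain vertical curves, and its contribution is estimated by semipositivity. In Sections~\ref{decomp} and~\ref{comparison} we decompose the discriminant and complete a square for the intersection pairing on the special fiber. Section~\ref{arbitrary} proves Theorem~\ref{general}.

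\subsection{Notation}
The quantities in both theorems are unchanged by strict Henselization and completion. We therefore take $R$ complete and $k$ algebraically closed. Put $Y=\P^1_R$. The special fiber of an $S$-scheme $X$ is $X_k$. We extend $\nu$ to $\overline K$, and $\phi$ is always admissible.

From now on $\chi$ is the coherent Euler characteristic, computed with lengths of $R$-modules. If a map $f$ of coherent sheaves on a model of $C$ is an isomorphism on the generic fiber, put
\[ \chi(f)=\chi(\coker f)-\chi(\ker f). \]
This is additive under composition.

On a regular model we write $\omega$ both for the relative dualizing sheaf and for a corresponding divisor. Two divisors have an intersection number if one is vertical or if they share no component. A vertical divisor $A$ has $A^2\le0$, with equality only for rational multiples of the fiber. If it is effective, $\chi(\O_A)=-\frac12A\cdot(A+\omega)$. We identify a horizontal divisor with a sum of points of $C(\overline K)$. For a prime divisor $E$, let $u_E\colon\widetilde E\to X$ be its normalization.

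Let $\Sigma=\sum_P\mu_PP+\sum_E\mu_EE$ be an effective divisor, split into horizontal and vertical parts. Let $f\colon\cN_1\to\cN_2$ be a map of line bundles on $\Sigma$ that is an isomorphism on the generic fiber. Filtering $\O_\Sigma$ by line bundles on its components gives
\begin{equation}\label{linebundles}
\chi(f)=\sum_P\mu_P\,\nu(f(P))+\sum_E\mu_E(\deg_E\cN_2-\deg_E\cN_1).
\end{equation}

\section{Construction of the models}\label{models}

Let $X\to W$ be the minimal resolution, and let $\rho\colon X\to Y$ be the induced map. A component $E$ of $X_k$ is \emph{exceptional} if it is contracted in $W$. Let $m_E$ be its multiplicity in $X_k$ and put $n_E=\deg\rho^*\O(1)|_E$, so that $n_E=0$ exactly when $E$ is exceptional.

Let $\cR$ be the divisor of zeros of $\rho^*\omega_{Y/S}\to\omega$. We write
\[ \cR=H+V,\qquad H=\sum_P(e_P-1)P,\qquad V=\sum_E v_EE, \]
where $e_P$ is the ramification index. The horizontal part $H$ has degree $b$. At a non-exceptional component, $v_E$ is the exponent of the different. Hence $s=\max\lceil v_E/m_E\rceil$, taken over the non-exceptional $E$, and the exponent of $t$ in $D$ is $a=\sum n_Ev_E$. Since $\omega_{Y/S}=\O(-2)$,
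\begin{equation}\label{RE}
\cR\cdot E=\omega\cdot E+2n_E,\qquad \omega\cdot V=\cR\cdot V-2a.
\end{equation}

\begin{lemma}\label{nef}
Every component $E$ of $X_k$ has $\cR\cdot E\ge0$. Equality holds exactly when $E$ is an exceptional $(-2)$-curve.
\end{lemma}
\begin{proof}
For exceptional $E$ this follows from minimality of the resolution and adjunction. Otherwise $n_E\ge1$, and it suffices to see that $\omega\cdot E\ge-1$. This is adjunction if $E^2<0$. If $E^2=0$, then $m_E\,\omega\cdot E=2g-2\ge0$.
\end{proof}

Let $\sigma\colon X\to X'$ contract the exceptional $(-2)$-curves \cite[Theorem 27.1]{Lip69}. Then $X'$ is a normal projective model dominating $W$, and its singularities are rational double points. In particular it is a local complete intersection, $R\sigma_*\O_X=\O_{X'}$, and $\sigma^*\omega_{X'/S}=\omega$. So $\cR$ is the pullback of a Cartier divisor on $X'$.

We also need Mumford's pullback from $W$ \cite{Mum61}. For a divisor $G$ on $X$, let $G^*$ be the $\Q$-divisor that differs from $G$ only in exceptional components and is orthogonal to all of them. This operation is linear and fixes divisors pulled back from $Y$. The exceptional curves have a negative definite intersection matrix, so $G^*\ge G$ whenever $G\cdot E\ge0$ for all exceptional $E$. In particular $G^*\ge0$ if the non-exceptional part of $G$ is effective. By Lemma~\ref{nef}, the exceptional $\Q$-divisor
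\[ Z=\cR^*-\cR \]
is effective, and it vanishes exactly when $X'=W$.

\begin{lemma}\label{RV}
We have $\cR\cdot V=H\cdot V^*+(V^*)^2+H\cdot Z+Z^2$.
\end{lemma}
\begin{proof}
We have $\cR^*\cdot V=\cR^*\cdot V^*=H\cdot V^*+(V^*)^2$ and $Z\cdot V=Z\cdot(\cR^*-Z-H)=-Z^2-H\cdot Z$. Subtract the second from the first.
\end{proof}

\section{The conductor as an Euler characteristic}\label{euler}

Let $X_0$ be a projective model of $C$ that is a local complete intersection. Its cotangent complex over $S$ is the sheaf $\Omega_{X_0/S}$, and there is a canonical map $\Omega_{X_0/S}\to\omega_{X_0/S}$. Put
\[ \delta(X_0)=\chi(\Omega_{X_0/S}\to\omega_{X_0/S}). \]
For regular $X_0$, Bloch's conductor formula \cite{Blo87} says that $-\Art(X_0/S)$ is the degree of the localized second Chern class of $\Omega_{X_0/S}$; see also \cite{Sai88}. The cone of the canonical map is supported on the special fiber and has trivial localized first Chern class. By the Whitney formula and Riemann--Roch, Bloch's formula is therefore the equality
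\begin{equation}\label{bloch}
-\Art(X_0/S)=\delta(X_0).
\end{equation}

The next lemma was observed by Eriksson \cite{Eri16}. We include a direct proof.

\begin{lemma}\label{rdp}
We have $\delta(X')=\delta(X)$.
\end{lemma}
\begin{proof}
By \cite{Lip69}, $\sigma$ is a composite of blow-ups $\tau\colon X_1\to X_0$ of rational double points. Each satisfies $R\tau_*\O_{X_1}=\O_{X_0}$ and $\tau^*\omega_{X_0/S}=\omega_{X_1/S}$. The projection formula gives $\delta(X_0)-\delta(X_1)=\chi(\LL_{X_1/X_0})$, where $\LL$ denotes the cotangent complex.

Near the center, $X_0$ is a divisor of multiplicity $2$ in a regular threefold $T_0$. Let $T_1\to T_0$ be the blow-up of the point, with exceptional divisor $E\cong\P^2_k$. Then $X_1$ is the total transform of $X_0$ minus $2E$, and $Q=X_1\cap E$ is a conic. The usual charts show that $\LL_{T_1/T_0}=\Omega_{E/k}$. The conormal bundle of $X_0$ pulls back to a subsheaf of that of $X_1$, with quotient $\O(2E)|_{2Q}$. The transitivity triangles now give
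\[ \chi(\LL_{X_1/X_0})=\chi(\Omega_{E/k}|_Q)-\chi(\O_Q(-2))-\chi(\O_Q(-1))=-4+3+1=0.\qedhere \]
\end{proof}

Put
\[ \cM=\sigma^*\Omega_{X'/Y}. \]
Locally $X'$ is cut out by $N$ equations in $\mathbb A^N_Y$. So $\cM$ is the cokernel of a square Jacobian matrix, whose determinant $\fr$ is an equation for $\cR$. It follows that $\cM$ is killed by $\fr$, has no embedded points, and has associated cycle $\cR$. Dividing both sides of $\sigma^*\Omega_{X'/S}\to\omega$ by $\rho^*\omega_{Y/S}$ gives a map
\[ c\colon\cM\to\omega|_{\cR}. \]

\begin{prop}\label{conductor}
We have $-\Art(X/S)=\chi(c)$.
\end{prop}
\begin{proof}
The map $c$ has the same kernel and cokernel as $\sigma^*\Omega_{X'/S}\to\omega$. A two-term locally free resolution of $\Omega_{X'/S}$ stays injective after pullback to $X$, so $\sigma^*\Omega_{X'/S}$ is the derived pullback. By the projection formula $\chi(c)=\delta(X')$. Now use Lemma~\ref{rdp} and \eqref{bloch}.
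\end{proof}

\section{Lower bounds along the special fiber}\label{lower}

Say that a coherent sheaf $\cF$ on $X$ is \emph{bounded} if, for every component $E$ of $X_k$, each torsion-free quotient of $u_E^*\cF$ of rank $i$ has degree at least $-4i\,\cR\cdot E$. Quotients of bounded sheaves are bounded.

\begin{prop}\label{bounded}
The sheaf $\sigma^*\Omega_{X'/S}$ is bounded. Hence so is $\cM$.
\end{prop}
\begin{proof}
If $\sigma$ contracts $E$, the pullback to $\widetilde E$ is a trivial bundle, and its quotients have non-negative degree. So assume that $E'=\sigma(E)$ is a curve. Then $\cR\cdot E\ge1$. If $I$ is the ideal of $E'$, there is an exact sequence
\[ I/I^2\to\Omega_{X'/S}|_{E'}\to\Omega_{E'/k}\to0. \]
The two outer terms have rank one. Let $\cN$ and $\mathcal T$ be their pullbacks to $\widetilde E$, modulo torsion. In a torsion-free quotient of the pullback of the middle term, the image of the first term is $0$ or $\cN$. The quotient by this image is torsion, or is an extension of $\mathcal T$ by a torsion sheaf. It therefore suffices to show that $\cN$ and $\mathcal T$ have degree at least $-4\,\cR\cdot E$.

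We use a computation sequence in the sense of Laufer \cite{Lau72}. Start with $E_0=E$. As long as some curve $\Theta$ contracted by $\sigma$ has $E_i\cdot\Theta>0$, put $E_{i+1}=E_i+\Theta$. By negative definiteness this stops, at a divisor $E^+$. Each step leaves $\sigma_*\O(-E_i)=I$ unchanged. It does not decrease the self-intersection, since $E_{i+1}^2=E_i^2+2E_i\cdot\Theta-2$. Thus $(E^+)^2\ge E^2$.

On a resolution of a rational singularity, a line bundle of non-negative degree on all exceptional curves is globally generated and has no $H^1$ \cite[Theorem 12.1]{Lip69}. Hence $I\O_X=\O(-E^+)$ and $R\sigma_*\O_{E^+}=\O_{E'}$. Therefore
\[ \deg\cN=-E\cdot E^+,\qquad 2p_a(E')-2=\omega\cdot E+(E^+)^2. \]
From $(E+E^+)^2\le0$, adjunction and \eqref{RE} we get
\[ \deg\cN\ge\tfrac12\bigl(E^2+(E^+)^2\bigr)\ge E^2\ge-\omega\cdot E-2\ge-3\,\cR\cdot E. \]

For $q\in\widetilde E$, let $c_q$ be the exponent at $q$ of the conductor of $\widetilde E\to E'$. The local ring of $E'$ contains functions of orders $c_q$ and $c_q+1$ at $q$. One of these orders is non-zero in $k$, so the differential of that function has order at most $c_q$. Also $\sum_qc_q\le2(p_a(E')-g(\widetilde E))$ by \cite[Chapter IV, no.~11]{Ser88}. Since $\mathcal T\subset\Omega_{\widetilde E/k}$, it follows that
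\[ \deg\mathcal T\ge2g(\widetilde E)-2-\sum_qc_q\ge-2-2p_a(E')=-4-\omega\cdot E-(E^+)^2. \]
If $E$ is exceptional, then $(E^+)^2\le-1$ and $\omega\cdot E=\cR\cdot E$. If not, then $(E^+)^2\le0$ and $\omega\cdot E\le\cR\cdot E-2$. In both cases $\deg\mathcal T\ge-3-\cR\cdot E\ge-4\,\cR\cdot E$.
\end{proof}

To pass from degrees to Euler characteristics, we use a version of the minimal reduction of a module.

\begin{lemma}\label{reduction}
Let $\Sigma$ be an effective divisor on $X$. Let $\cG$ be a coherent $\O_\Sigma$-module that is free of rank $i$ at every generic point of $\Sigma$. There is a locally free $\O_\Sigma$-submodule $\cN\subset\cG$ of finite colength such that $u_E^*\cN\cong u_E^*\cG/\tors$ for every component $E$ of $\Sigma$.
\end{lemma}
\begin{proof}
The sheaf $\cG$ is locally free away from finitely many closed points $q$ of $X_k$. Since $k$ is infinite, we can choose $i$ elements of $\cG_q$ that give a basis of $u_E^*\cG/\tors$ on each of the finitely many branches of $\Sigma$ through $q$. By Nakayama's lemma they form a basis at the generic points of these branches. As $\Sigma$ has no embedded points, they generate a free submodule of finite colength. Replace each $\cG_q$ by this submodule.
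\end{proof}

Let $\cF$ be a coherent torsion sheaf on $X$. At the generic point of a prime divisor $E$, it is a direct sum of cyclic modules of lengths $l_{E,1}\ge l_{E,2}\ge\cdots$. We call the divisors $A_i=\sum_El_{E,i}E$ the \emph{elementary divisors} of $\cF$. Their sum is the cycle of $\cF$.

\begin{prop}\label{chibound}
Let $\cF$ be a bounded sheaf supported on the special fiber, with elementary divisors $A_i$ and cycle $A$. Then
\[ \chi(\cF)\ge-\tfrac12\,\omega\cdot A-4\,\cR\cdot A-\tfrac12\sum_iA_i^2. \]
\end{prop}
\begin{proof}
Dividing by the largest subsheaf of finite length does not increase $\chi$. So we may assume that $\cF$ is killed by $\O(-A_1)$. Let $\cF_i$ be the image of $\cF(-A_i)\to\cF$. These subsheaves increase from $\cF_1=0$ to $\cF$.

Put $\Sigma_i=A_i-A_{i+1}$. The sheaf $\cF_{i+1}/\cF_i$ is a quotient of $\cF(-A_{i+1})$. It is an $\O_{\Sigma_i}$-module, free of rank $i$ at the generic points. Apply Lemma~\ref{reduction}, and Riemann--Roch to the resulting vector bundle on $\Sigma_i$. Boundedness gives
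\begin{align*}
\chi(\cF_{i+1}/\cF_i)&\ge i\bigl(\chi(\O_{\Sigma_i})-(4\cR+A_{i+1})\cdot\Sigma_i\bigr)\\
&=i\bigl(\chi(\O_{A_i})-\chi(\O_{A_{i+1}})-4\,\cR\cdot\Sigma_i\bigr).
\end{align*}
Summing over $i$ yields $\chi(\cF)\ge\sum_i\chi(\O_{A_i})-4\,\cR\cdot A$, which is the claim.
\end{proof}

\section{Half of the Hessian}\label{hessian}

Since $\fr$ kills $\cM$, the rule $\fr\mapsto d\fr$ defines a map $\O(-\cR)|_{\cR}\to\cM$. To obtain the right power of $2$ in Theorem~\ref{main}, we must divide this map by $2$. We do so with the determinant of divided differences, or Bezoutian, of Scheja and Storch \cite{SS75}.

\begin{lemma}\label{eta}
There is a map $\eta\colon\O(-\cR)|_{\cR}\to\cM$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item If $\fr$ is a local equation for $\cR$ on $X'$, then $2\eta(\fr)=d\fr$.
\item If $E$ is non-exceptional and $m_En_E\le2$, then $\eta$ is surjective at the generic point of $E$.
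\item If $n=2$ and $X'=W$, then $\eta$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct $\eta$ on $X'$ and pull it back. Locally, let $X'\subset\mathbb A^N_Y$ have equations $f_1,\dots,f_N$ in variables $y_1,\dots,y_N$. Let $\bar y_j\in\O_{X'}$ be the image of $y_j$. In $\O_{X'}[y]$ write
\[ f_i(y)=\sum_j\gamma_{ij}(y)(y_j-\bar y_j). \]
Then $J=\gamma(\bar y)$ is the Jacobian matrix. Let $J^{ij}$ be its cofactors, put $\fr=\det J$, and define
\[ \eta(\fr)=\sum_l(\partial_l\det\gamma)(\bar y)\,d\bar y_l=\sum_{i,j,l}J^{ij}\,(\partial_l\gamma_{ij})(\bar y)\,d\bar y_l\ \in\Omega_{X'/Y}. \]

Cramer's rule, applied to the relations $df_{i'}=0$ for $i'\ne i$, shows that $J^{ij}d\bar y_l$ is symmetric in $j$ and $l$. So $\eta(\fr)$ depends on $\gamma$ only through the quadratic forms $\sum_{j,l}(\partial_l\gamma_{ij})(\bar y)\xi_j\xi_l$. These are the second order Taylor terms of the $f_i$, so the choice of $\gamma$ is irrelevant. At $\bar y$ we have $\partial_j\partial_lf_i=\partial_l\gamma_{ij}+\partial_j\gamma_{il}$. The same symmetry then gives
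\[ d\fr=\sum_{i,j,l}J^{ij}\,(\partial_j\partial_lf_i)(\bar y)\,d\bar y_l=2\eta(\fr). \]

Changing the equations by an invertible matrix $u(y)$ replaces $\gamma$ by $u\gamma$. This multiplies both $\fr$ and $\eta(\fr)$ by $\det u(\bar y)$, because $\fr$ kills $\Omega_{X'/Y}$. Adding a variable $y_{N+1}$ with an equation $y_{N+1}-p(y_1,\dots,y_N)$ does not change $\det\gamma$. Any two presentations are locally connected by these operations, so the maps glue. This proves (a).

The construction commutes with \'etale base change on $Y$. For a quadratic algebra with equation $y^2+Qy-P$, we have $\gamma=y+\bar y+Q$, so $\eta(\fr)=d\bar y$ generates the differentials. This proves (c). In (b), the Henselized local ring at the generic point of $E$ is free of rank $m_En_E$ over that of $Y$. It is therefore trivial or quadratic, and (b) follows.
\end{proof}

\section{A decomposition of the discriminant}\label{decomp}

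In this section and the next, $\cha K\ne2$ and $\phi$ is simple. Then $H$ is reduced, $r=b$, and $D=t^aB$ up to a unit. Hence
\begin{equation}\label{Delta}
\nu(\Delta_\phi)=\nu(\disc B)+(2b-2)a-2b\,\nu(2).
\end{equation}
Write
\[ \rho^*\divi B=2H+H'+T, \]
where $H'$ is horizontal and $T$ is exceptional. Thus $H'$ consists of the unramified points above the branch points. On the generic fiber, $\fr$ is a uniformizer at each ramification point. By Lemma~\ref{eta}(a), $\eta$ is therefore an isomorphism there.

\begin{prop}\label{difference}
We have
\[ \nu(\Delta_\phi)+\Art(X/S)=H\cdot H'^*+2H'^*\cdot V-2(V^*)^2-2Z^2+\chi(\eta). \]
\end{prop}
\begin{proof}
We compute $\chi(c\eta)$ by \eqref{linebundles}. Let $P$ be the ramification point above $\alpha_i$. Choose an affine coordinate $x$ on $Y$ that is regular at the reduction of $\alpha_i$, and view $B$ as a polynomial in $x$. Then $\nu(B'(\alpha_i))=\theta_i$. Let $\omega_0$ generate $\omega_{X'/S}$ near the specialization of $P$, and write $dx=\fr\,\omega_0$.

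On $X$, factor $\fr=hv$ and $B=h^2w$, where $h$, $v$ and $w$ are local equations for $H$, $V$ and $H'+T$. Differentiating gives $B'hv\,\omega_0=2hw\,dh+h^2dw$. After dividing by $h$, we find $B'v\,\omega_0=2w\,dh$ at $P$. Consequently, at $P$,
\[ c\eta(\fr)=\tfrac12\,v\,dh=\frac{B'v^2}{4w}\,\omega_0. \]
Summing over $P$ and adding the vertical terms gives
\[ \chi(c\eta)=\nu(\disc B)-2b\,\nu(2)+H\cdot(2V-H'-T)+(\omega+\cR)\cdot V. \]

The divisor $2V-H'-T=2\cR-\rho^*\divi B$ equals $2V^*-H'^*-2Z$. Substituting this, \eqref{RE} and Lemma~\ref{RV}, we obtain
\[ \chi(c\eta)=\nu(\disc B)-2b\,\nu(2)-2a-H\cdot H'^*+4H\cdot V^*+2(V^*)^2+2Z^2. \]
Moreover $ba=(\rho^*\divi B)\cdot V=2H\cdot V^*+H'^*\cdot V$. Comparison with \eqref{Delta} shows that
\[ \nu(\Delta_\phi)-\chi(c\eta)=H\cdot H'^*+2H'^*\cdot V-2(V^*)^2-2Z^2. \]
Finally, $-\Art(X/S)=\chi(c\eta)-\chi(\eta)$ by Proposition~\ref{conductor}.
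\end{proof}

\section{Comparison for simple covers}\label{comparison}

Let $\cF=\coker\eta$. This sheaf is bounded and is supported on the special fiber. Let $A_i$ be its elementary divisors and $A=\sum_Ea_EE$ its cycle. Since $\cF$ is a quotient of $\cM$, we have $0\le A\le V$.

\begin{lemma}\label{cusps}
We have $\chi(\eta)\ge-2\,\cR\cdot A-\frac12A^2-\frac12\sum_iA_i^2$.
\end{lemma}
\begin{proof}
The image of $\eta$ is a quotient of $\O(-\cR)$. It has cycle $\cR-A$, and it has no embedded points because it lies in $\cM$. So it is $\O(-\cR)|_{\cR-A}$, and $\ker\eta=\O(A-2\cR)|_A$. Therefore
\[ \chi(\ker\eta)=-2\,\cR\cdot A+\tfrac12A^2-\tfrac12\,\omega\cdot A. \]
Subtract this from the bound for $\chi(\cF)$ in Proposition~\ref{chibound}.
\end{proof}

\begin{lemma}\label{vertical}
We have $H'^*\cdot V\ge H^*\cdot A$.
\end{lemma}
\begin{proof}
Both $H^*\cdot E$ and $H'^*\cdot E$ vanish for exceptional $E$, and both are non-negative for the other components. As $a_E\le v_E$, it suffices to show that $H'^*\cdot E\ge H^*\cdot E$ for non-exceptional $E$ with $a_E>0$. For such $E$, Lemma~\ref{eta}(b) gives $m_En_E\ge3$. Also $m_E\,H^*\cdot E\le H^*\cdot X_k=b$. Hence
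\[ H'^*\cdot E=b\,n_E-2H^*\cdot E\ge(m_En_E-2)\,H^*\cdot E\ge H^*\cdot E.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Insert Lemma~\ref{cusps} into Proposition~\ref{difference}. Since $\cR=H^*+V^*-Z$ and $V^*\cdot Z=0$, the result is
\begin{equation}\label{square}
\begin{split}
\nu(\Delta_\phi)+\Art(X/S)\ \ge\ {}&H\cdot H'^*+2\,(H'^*\cdot V-H^*\cdot A)\\
&-\tfrac12\,(A+2V^*-2Z)^2-\tfrac12\sum_iA_i^2.
\end{split}
\end{equation}
The first term on the right is non-negative, since $H'^*$ is effective and shares no component with $H$. The second is non-negative by Lemma~\ref{vertical}. The remaining terms are non-negative because vertical divisors have non-positive square. Together with \eqref{liu}, this gives
\[ -\Art(\cX/S)\le-\Art(X/S)\le\nu(\Delta_\phi). \]

Suppose that equality holds throughout. Then $X=\cX$, and all terms on the right of \eqref{square} vanish. Each $A_i$ is then a rational multiple of $X_k$, and so is $A$. It follows that $(V^*)^2+Z^2=(V^*-Z)^2=0$. Hence $Z=0$, that is, $W=X'$ has only rational double points.

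Conversely, suppose that $n=2$, that $W=X'$ and that $X=\cX$. Then $H'=0$ and $Z=0$, and $\chi(\eta)=0$ by Lemma~\ref{eta}(c). Either $W_k$ is irreducible or $a=0$, so $V^*$ is a multiple of $X_k$. Proposition~\ref{difference} now gives equality.
\end{proof}

\begin{remark}\label{sharp}
The inequality is sharp in each degree $n\ge3$ as well. Suppose that $n!$ is invertible in $k$. Take general monic polynomials $f,h\in R[x]$ of degree $n$, with critical values $c_i$ and $c'_j$. After adding a constant to $h$, we may assume that $c_1-c_1'$ is a uniformizer and that all other differences $c_i-c'_j$ are units. The projective closure of $f(y)=h(x)$ is regular, and its special fiber is irreducible with a single node. So $-\Art(\cX/S)=1$. For the projection to the $x$-line, $D$ is a unit times $\prod_i(h(x)-c_i)$, and $\nu(\Delta_\phi)=1$.
\end{remark}

\begin{corollary}\label{components}
Under the hypotheses of Theorem~\ref{main}, let $N$ be the number of geometric components of the special fiber of $\cX$, and let $\tilde f$ be the conductor exponent of the Jacobian of $C$. Then $N+\tilde f\le\nu(\Delta_\phi)+1$.
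\end{corollary}
\begin{proof}
Combine the theorem with \eqref{liu}.
\end{proof}

\section{Comparison for arbitrary covers}\label{arbitrary}

Now let $\phi$ be any admissible cover. The map $\eta$ need not be surjective on the generic fiber, so we replace its image by a line bundle obtained from Lemma~\ref{reduction}. A point $P\in C(\overline K)$ extends to a point of $X'$ with values in the valuation ring of $\overline K$. Let $j_P$ be the valuation of the ideal defined by the image of $P^*\Omega_{X'/S}\to P^*\omega_{X'/S}$.

\begin{prop}\label{upper}
We have $-\Art(X/S)\le(\omega+4\cR)\cdot V+\sum_P(e_P-1)j_P$.
\end{prop}
\begin{proof}
Let $M_1\ge M_2\ge\cdots$ be the elementary divisors of $\cM$. Since $\cM$ is cyclic on the generic fiber, $M_i$ is vertical for $i\ge2$. Put $\Sigma=M_1-M_2=H+V_0$, with $V_0$ vertical, and put $A=\cR-\Sigma=V-V_0$.

Let $\cG$ be the image of $\cM(-M_2)\to\cM$. It is an $\O_\Sigma$-module, free of rank one at the generic points. Choose a line bundle $\cN\subset\cG$ on $\Sigma$ as in Lemma~\ref{reduction}. The map $c$ sends $\cN$ into the subsheaf of $\omega|_\cR$ killed by $\O(-\Sigma)$, which is $\omega(-A)|_\Sigma$. Let $c_0\colon\cN\to\omega(-A)|_\Sigma$ be the induced map. Then
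\[ \chi(c)=\chi(c_0)+\chi(\omega|_A)-\chi(\cM/\cN)\le\chi(c_0)+\chi(\omega|_A)-\chi(\cM/\cG). \]

We estimate these three terms. On a component $E$ of $V_0$, Proposition~\ref{bounded} gives $\deg_E\cN\ge-(4\cR+M_2)\cdot E$. On the normalization of a component of $H$, the bundle $\cN$ pulls back to the torsion-free quotient of $\cM(-M_2)$. So \eqref{linebundles} gives
\[ \chi(c_0)\le\sum_P(e_P-1)j_P+(\omega+4\cR)\cdot V_0-(A-M_2)\cdot\Sigma. \]
Next, $\chi(\omega|_A)=\frac12\omega\cdot A-\frac12A^2$. Finally, $\cM/\cG$ is bounded, with elementary divisors $M_2,M_2,M_3,\dots$ and cycle $A$. Proposition~\ref{chibound} gives
\[ -\chi(\cM/\cG)\le\tfrac12\,\omega\cdot A+4\,\cR\cdot A+\tfrac12M_2^2+\tfrac12\sum_{i\ge2}M_i^2. \]

Add these, and put $A'=A-M_2\ge0$. Using $\Sigma=\cR-A$, we get
\[ \chi(c)\le\sum_P(e_P-1)j_P+(\omega+4\cR)\cdot V-\cR\cdot A'+\tfrac12(A')^2+\tfrac12\sum_{i\ge2}M_i^2. \]
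The last three terms are non-positive, the first of them by Lemma~\ref{nef}. Proposition~\ref{conductor} finishes the proof.
\end{proof}

Put $\beta=t^sB$, and let $\cB$ be the closure in $X$ of the reduced preimage of the branch locus. Define a vertical divisor $U$ by
\[ \rho^*\divi\beta=\cR+\cB+U. \]
Then $U^*=sX_k-V^*$, which is effective by the choice of $s$. Moreover
\begin{equation}\label{U}
U=U^*+Z+(\cB^*-\cB)\ge U^*+Z\ge0.
\end{equation}

\begin{lemma}\label{residue}
Both $\sum_P(e_P-1)j_P$ and $H\cdot U$ are at most $\sum_id_i\theta_i+bs$.
\end{lemma}
\begin{proof}
Let $P$ lie above $\alpha_i$. Choose $x$, $\omega_0$ and $\fr$ with $dx=\fr\,\omega_0$, as in the proof of Proposition~\ref{difference}. The function $w=\beta/\fr$ is a local equation for $\cB+U$. By \eqref{U} and the normality of $X'$, it is regular on $X'$ near the specialization of $P$.

The form $d\beta/\beta=\beta'\omega_0/w$ has residue $e_P$ at $P$, and $w$ has a simple zero there. Hence $(dw/\omega_0)(P)=\beta'(\alpha_i)/e_P$, which has valuation at most $\theta_i+s$. In particular $j_P\le\theta_i+s$.

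On $X$, factor $w=w_1w_2$ into equations for $\cB$ and $U$. Then $dw/\omega_0=w_2\,dw_1/\omega_0$ at $P$, and $dw_1/\omega_0$ is a regular function. So $\nu(w_2(P))\le\theta_i+s$ as well. Multiply both bounds by $e_P-1$ and sum over $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Lemma~\ref{RV} and \eqref{U},
\[ \cR\cdot V\le H\cdot(V^*+Z)\le H\cdot(V^*+U-U^*)\le H\cdot U+bs. \]
The last step uses $V^*-U^*\le sX_k$. By \eqref{RE} we have $(\omega+4\cR)\cdot V\le5\,\cR\cdot V$. Proposition~\ref{upper} and Lemma~\ref{residue} now give
\[ -\Art(\cX/S)\le-\Art(X/S)\le6\Bigl(\sum_id_i\theta_i+bs\Bigr)+5bs, \]
which is the first inequality.

For the second, note that $d_i\le n-1$ and $2n\le b\le(n-1)r$. Thus $r\ge3$, and so $11r\le9(2r-2)$. It remains to use $\nu(\disc\beta)=\sum_i\theta_i+(2r-2)s$.
\end{proof}

In characteristic zero, the conductor is thus bounded in terms of the degree and the branch data alone.

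\begin{corollary}
If $\cha K=0$, then every cover $C\to\P^1_K$ of degree $n$ satisfies
\[ -\Art(\cX/S)\le6\sum_id_i\theta_i+11\,b\,\Bigl(1+\max_{1\le m\le n}\nu(m)\Bigr). \]
\end{corollary}
\begin{proof}
Consider an extension of complete discrete valuation rings of characteristic zero, of degree $m$ and ramification index $e$, with arbitrary residue fields. By a result of Lenstra \cite[Proposition 4.1.1]{Jav14}, its different has exponent at most $e-1+e\,\nu(m)$. Applying this at the generic points of $W_k$ gives $s\le1+\max_{m\le n}\nu(m)$.
\end{proof}

\begin{remark}\label{open}
It is natural to ask whether
\[ -\Art(\cX/S)\le(n-1)\,\nu(\disc(t^sB)) \]
holds for every admissible cover. The coefficient could not be lowered, because $y^n=x^n-t$ gives equality when $n\geq3$ and $\cha k\nmid n$ \cite{OSS26}. Theorem~\ref{general} gives this inequality, in every residue characteristic, whenever all $d_i\le(n-1)/6$. Indeed, in that case $r>12$, so $11bs\le(n-1)(2r-2)s$. For the remaining covers we prove it only up to the factor $9$, or $6$ when $s=0$.
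\end{remark}

\begin{thebibliography}{Mum61}

\bibitem[Blo87]{Blo87} S. Bloch, \emph{Cycles on arithmetic schemes and Euler characteristics of curves}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987), 421--450.

\bibitem[Eri16]{Eri16} D. Eriksson, \emph{Discriminants and Artin conductors}, J. Reine Angew. Math. \textbf{712} (2016), 107--121; arXiv:1106.3096.

\bibitem[Ive70]{Ive70} B. Iversen, \emph{Numerical invariants and multiple planes}, Amer. J. Math. \textbf{92} (1970), 968--996.

\bibitem[Jav14]{Jav14} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, with an appendix by P. Bruin, Algebra Number Theory \textbf{8} (2014), 89--140.

\bibitem[Lau72]{Lau72} H. Laufer, \emph{On rational singularities}, Amer. J. Math. \textbf{94} (1972), 597--608.

\bibitem[Lip69]{Lip69} J. Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

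\bibitem[Liu94]{Liu94} Q. Liu, \emph{Conducteur et discriminant minimal de courbes de genre $2$}, Compositio Math. \textbf{94} (1994), 51--79.

\bibitem[Mum61]{Mum61} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES \textbf{9} (1961), 5--22.

\bibitem[OS19]{OS} A. Obus and P. Srinivasan, \emph{Conductor-discriminant inequality for hyperelliptic curves in odd residue characteristic}, arXiv:1910.02589.

\bibitem[OSS26]{OSS26} A. Obus, P. Srinivasan and C. Stewart, \emph{Conductor-discriminant inequality for tamely ramified cyclic covers I}, arXiv:2609.20553.

\bibitem[Sai88]{Sai88} T. Saito, \emph{Conductor, discriminant, and the Noether formula of arithmetic surfaces}, Duke Math. J. \textbf{57} (1988), 151--173.

\bibitem[SS75]{SS75} G. Scheja and U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

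\bibitem[Ser88]{Ser88} J.-P. Serre, \emph{Algebraic groups and class fields}, Graduate Texts in Mathematics 117, Springer, 1988.

\bibitem[Spe24]{Spe24} H. Spencer, \emph{Wild conductor exponents of curves}, arXiv:2409.12688.

\bibitem[Sri15]{Sri15} P. Srinivasan, \emph{Conductors and minimal discriminants of hyperelliptic curves with rational Weierstrass points}, arXiv:1508.05172.

\bibitem[Sri19]{Sri19} P. Srinivasan, \emph{Conductors and minimal discriminants of hyperelliptic curves: a comparison in the tame case}, arXiv:1910.08228.

\bibitem[Ste26]{Ste26} C. Stewart, \emph{Conductor-discriminant inequality for tamely ramified cyclic covers II}, arXiv:2609.20585.

\end{thebibliography}

\end{document}
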